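# Which Belavin–Drinfeld brackets admit cluster structures?

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gekhtman–Shapiro–Vainshtein conjecture predicts a compatible generalized cluster structure for every Belavin–Drinfeld bracket on a simple group, on its double and on its Poisson dual. We determine exactly when such a structure exists, in all three families and all Lie types. The conjecture holds on the group for every aperiodic pair, and for every Belavin–Drinfeld Poisson–Lie structure when $w_0=-1$. It is false in general: it fails for a Poisson–Lie structure on $\mathrm{Spin}_{10}$, for a pair on $SL_5$, and for all doubles and duals outside type A.

## 1. Introduction

Let $G$ be a simply connected simple complex group. Two Belavin–Drinfeld (BD) data, with nilpotent isometries $\gamma_r,\gamma_c$, define a Poisson bracket $\pi$ on $G$ and a bracket $\pi^D$ on $G\times G$. They are Poisson–Lie when the two data coincide. A single datum defines a bracket $\pi^\dagger$ on $G$ that models the dual group. The **GSV conjecture** [GSV12], in its current form [GV, §1.1], says that each of these Poisson varieties has a complete compatible generalized cluster structure.

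Consider the partial map $\upsilon=\gamma_r^{-1}(-w_0)\gamma_c(-w_0)$ on simple roots. The pair is *aperiodic* if $\upsilon$ has no periodic points. The best previous results are the following.

* The conjecture holds for $(G,\pi)$ with trivial data [BFZ, GSV12, QY].
* It holds for aperiodic pairs on $SL_n$ [GSV19, GSV23] and on $Sp_{2n}$ [ES]. Eisner and Stella [ES] also give candidate seeds for aperiodic pairs in all types.
* Particular periodic pairs in type A are treated in [GSV20, GSV26].
* It holds for the double of $SL_n$ with aperiodic oriented data [GSV18, V], and for $(SL_n,\pi^\dagger)$ with all data [GV].
* Liu and Voloshyn [LV] show that a Poisson map $\mathcal U$ from a standard-class bracket to $\pi$ is birational for aperiodic pairs, in every type. They leave the converse open.

Call the pair **untwisted** if, whenever a power of $\upsilon$ maps a connected component of its set of periodic points to itself, it is the identity on that component.

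**Theorem 1.** Let $G$ have rank at least $2$. A regular, complete, compatible generalized cluster structure exists

1. on $(G,\pi)$ if and only if the pair is untwisted;
2. on $(G\times G,\pi^D)$ if and only if $G=SL_n$ and the pair is untwisted;
3. on $(G,\pi^\dagger)$ if and only if $G=SL_n$.

In all other cases there is not even a Zariski open torus with log-canonical coordinates.

The group $SL_2$ has only trivial data and is covered by the earlier work.

**Corollary 2.**

(a) For every $G$ and every aperiodic pair, $\mathbb C[G]$ is an ordinary upper cluster algebra compatible with $\pi$.

(b) The conjecture holds for all BD Poisson–Lie structures on groups of types $B_n,C_n,D_{2n},E_7,E_8,F_4,G_2$. It also holds on $SL_n$ and its double for all oriented pairs, periodic or not.

(c) It fails on $\mathrm{Spin}_{10}$ for $\gamma_r=\gamma_c:\ 4\mapsto1,\ 3\mapsto2,\ 5\mapsto3$ (Bourbaki numbering). It fails on $SL_5$ for $\gamma_c:1\mapsto3,\ 2\mapsto4$ and $\gamma_r:3\mapsto2,\ 4\mapsto1$.

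(d) On $G$, aperiodicity is equivalent to birationality of $\mathcal U$, and also to the existence of an open leaf for the BD torus.

### Cluster conventions

We use generalized seeds of geometric type in the sense of Chekhov and Shapiro [CS]. A seed has mutable variables $x_1,\dots,x_r$, frozen variables, and exchange polynomials
$$P_j=\sum_{s=0}^{d_j}p_{j,s}\Big(\prod_i x_i^{[\beta_{ij}]_+}\Big)^{s}\Big(\prod_i x_i^{[-\beta_{ij}]_+}\Big)^{d_j-s}.$$
Here $(\beta_{ij})$ is skew-symmetrizable, and $p_{j,0},\dots,p_{j,d_j}$ are monomials in the frozen variables with no common factor.

Mutation at $l$ replaces $x_l$ by $x_l'=P_l/x_l$. For $j\ne l$, the new $P_j$ is obtained by substituting $x_l=(P_l|_{x_j=0})/x_l'$ and renormalizing by a Laurent monomial.

The structure is *regular* if all its variables are regular functions. It is *complete* if the coordinate ring is the intersection of the Laurent rings of all seeds, with frozen variables not inverted. It is *compatible* if every extended cluster is log-canonical.

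The seeds of [GSV18] are a special case of this definition, in which $p_{j,0}$ and $p_{j,d_j}$ are coprime. Our nonexistence results hold with either definition. Our existence results use the definition above; Remark 10 discusses the extra coprimality.

### Method

We construct a Grothendieck–Springer cover of the Poisson variety and compute its Picard group. Using it, we show that every log-canonical open torus yields a seed, and we read off the obstructions. We then construct one such torus whenever the obstructions vanish.

The orbit geometry follows ideas of Yakimov and Lu–Yakimov [Y, LY]. Viewing exchange relations as blow-ups is due to Gross, Hacking and Keel [GHK]. Galois actions on Picard groups are a classical obstruction to rationality; compare [CKPR].

## 2. One model for the three families

From now on $G$ is simply connected and semisimple, with no factor $SL_2$. Fix a pinning, with Borel subgroups $B=HN$ and $B^-$, and Tits lifts $\bar w$.

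Put $\mathbb G=G\times G$, and let $\sigma$ swap the factors. The symbols $\mathbb B,\mathbb H,\mathbb N,\mathfrak g,\mathfrak h,\mathfrak n$ refer to $\mathbb G$, as do the set $\Pi$ of simple roots and the weight lattice $\Lambda$. We identify $\mathfrak h$ with $\mathfrak h^*$ by the Killing form, and write $\xi=\xi_<+\xi_0+\xi_>$ for the triangular decomposition. For $S\subset\Pi$ we have parabolics $\mathbb P_S=\mathbb L_S\mathbb U_S$ and $\mathbb P_S^-=\mathbb L_S\mathbb U_S^-$. We put $\mathbb G_S=[\mathbb L_S,\mathbb L_S]$ and $\mathbb N_S=\mathbb N\cap\mathbb L_S$.

Let $\gamma:I\to\Pi$ be a nilpotent isometry, where $I\subset\Pi$. It induces nilpotent endomorphisms $\gamma$ of $\mathbb N$ and $\gamma^*$ of $\mathbb N^-$. A *BD operator* for $\gamma$ is a map $R$ with $R+R^*=1$, $R\mathfrak h\subset\mathfrak h$ and
$$R|_{\mathfrak n}=\frac1{1-\gamma},\qquad R|_{\mathfrak n^-}=\frac{-\gamma^*}{1-\gamma^*},\qquad R(\alpha-\gamma\alpha)=\alpha\quad(\alpha\in I).\tag{1}$$
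The last condition is equivalent to $\alpha(R\xi)=(\gamma\alpha)((R-1)\xi)$ for $\xi\in\mathfrak h$.

The group $\mathbb G$ acts on
$$X=\{(g,g^{-1})\}\subset\mathbb G,\qquad X\cong G,$$
by $h\mapsto\sigma(u)^{-1}hu$. The gradient for this action is $Df=(\nabla^Lf,-\nabla^Rf)$, where $\nabla^L$ and $\nabla^R$ differentiate along right and left multiplication. Set
$$\{f,f'\}=\langle (R-\tfrac12)Df,Df'\rangle.\tag{2}$$
The BD torus $\mathbb T=\{t\in\mathbb H:\alpha(t)=(\gamma\alpha)(t)\text{ for }\alpha\in I\}^\circ$, with Lie algebra $\mathfrak t$, preserves this bracket.

Put $\tau=\sigma\gamma:I\to J$, where $J=\tau(I)$. The $\tau$-orbits in $\Pi$ are *strings* and *cycles*. Let $K$ be the union of the cycles. Call $\tau$ **admissible** if every connected component of $K$ has type A, and every power of $\tau$ preserving a component is the identity on it.

**Theorem 3.** The following are equivalent:

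(i) $\tau$ is admissible;

(ii) $X$ contains an open torus with log-canonical coordinates;

(iii) $X$ has a regular, complete, compatible generalized cluster structure.

When they hold, the structure can be chosen independently of $R|_{\mathfrak h}$. It has one frozen variable for each $\tau$-orbit, its exchange matrix has full rank, and its global toric action is that of $\mathbb T$. Each seed has one exchange polynomial of degree $n$ for each $\tau$-orbit of components of $K$ of type $A_{n-1}$. All other exchange polynomials are binomials.

**Theorem 3 implies Theorem 1.** The bracket $\pi$ is
$$\langle R^c\nabla^Lf,\nabla^Lf'\rangle-\langle R^r\nabla^Rf,\nabla^Rf'\rangle.$$
Left translation by $\bar w_0^{-1}$ turns it into (2), with $R=R^c\oplus \mathrm{Ad}_{\bar w_0}^{-1}(R^r)^*\mathrm{Ad}_{\bar w_0}$. Then $\tau$ exchanges the two copies of the Dynkin diagram, and on the first copy $\tau^2=(-w_0)\upsilon(-w_0)$.

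A component of the domain of $\gamma_c$ has type A. Otherwise $\gamma_c$ would fix the branch node or the multiple edge, contradicting nilpotency. So admissible means untwisted.

For a BD operator $Q$ on $\mathrm{Lie}\,G$, put
$$\tilde Q(d_1,d_2)=(Qd_1+(Q-1)d_2,\ Qd_1+Qd_2).$$
By (1) this is a BD operator. Its isometry is the identity from the first copy to the second, and the isometry of $Q$ from the second copy to the first. Also
$$\langle\tilde Qd,d'\rangle=\langle Q(d_1+d_2),d_1'+d_2'\rangle-\langle d_2,d_1'\rangle .$$

Comparing with the formulas in [GSV18, V], $\pi^D$ is the bracket $\pi$ on $G\times G$ for the pair $\tilde R^r,\tilde R^c$, with the factors interchanged. The associated partial map is $\mathrm{id}\sqcup\upsilon$.

Finally, by [GV], $\pi^\dagger$ is $\langle Q\delta f,\delta f'\rangle-\langle\delta f,\nabla^Lf'\rangle$, where $\delta=\nabla^L-\nabla^R$. This is (2) with $R=\tilde Q$. Here $K$ is one whole copy of the diagram, and $\tau|_K=\mathrm{id}$. ∎

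The implication (iii)⇒(ii) follows by inverting an extended cluster. Section 5 proves that (ii) implies (i) and (iii). Section 6 proves (i)⇒(ii).

### Quoted results

Besides standard Lie theory and algebraic geometry, we use three results.

**(F1)** [BFZ, Theorem 2.10 and Lemma 2.12]. Let $u_k$ run over the prefixes of a reduced word for $u$, including the empty prefix. The distinct minors $\Delta_{u_k\omega_i,\omega_i}$ are coordinates on the open torus of $BuB/N$ where they do not vanish.

Each double reduced word gives a seed on $G^{w_0,w_0}$ with frozen variables $\Delta_{w_0\omega_i,\omega_i}$ and $\Delta_{\omega_i,w_0\omega_i}$. This seed and its neighbours define open tori that cover $G^{w_0,w_0}$ up to codimension two. Consecutive variables with the same index $i$ have exchange matrix entry $\pm1$.

**(F2)** [FG, §9]. Let $m\ge2$, let $A_0=1$ and $A_1,\dots,A_m\in GL_n$, and write $A^{(i)}$ for the first $i$ columns of $A$. The distinct nonconstant determinants
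$$\det[A_0^{(i)},A_{s-1}^{(j)},A_s^{(k)}],\qquad i+j+k=n,\quad 2\le s\le m,$$
are coordinates on the open torus of $GL_n\backslash(GL_n/N)^{m+1}$ where they do not vanish.

**(F3)** [GSV18; GV, §1.2–1.3]. For $U\in GL_n$, take the coefficients $c_1,\dots,c_n$ of the characteristic polynomial, and
$$\varphi_{kl}=\det[e_1,\dots,e_k,\ Ue_1,\dots,Ue_l,\ U^2e_1,\dots,U^{n-k-l+1}e_1]\qquad(k,l\ge1,\ k+l\le n).$$
Up to signs and reversal of the basis, these belong to one extended cluster of a regular complete structure compatible with the standard $\pi^\dagger$.

## 3. Orbits and frozen variables

Let $\mathbb G\times\mathbb G$ act on $\mathbb G$ by $(p',p)\cdot h=p'hp^{-1}$. Let $\mathbf L\subset\mathbb P_J^-\times\mathbb P_I$ be generated by $\mathbb U_J^-\times\mathbb U_I$, the pairs $(\tau g,g)$ with $g\in\mathbb G_I$, and the torus
$$\mathbf T=\{(t',t)\in\mathbb H^2:(\tau\alpha)(t')=\alpha(t)\text{ for }\alpha\in I\}^\circ.$$
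We embed $\mathbb N$ in $\mathbf L$ by $n\mapsto(\tau n,n)$, and $\mathbb T$ by $t\mapsto(\sigma t,t)$. Put $\tau^*=\gamma^*\sigma$.

**Lemma 4.** The action map $\mathbf L\times X\to\mathbb G$ is smooth. At $h\in X$, the space $T_hX\cap T_h(\mathbf L\cdot h)$ is spanned by the Hamiltonian vectors and $\mathfrak t$.

*Proof.* Put $\ell(\xi)=(\sigma(R-1)\xi,R\xi)$. By (1) and a dimension count, $\mathrm{Lie}\,\mathbf L=\ell(\mathfrak g)\oplus\mathfrak t$.

The map $\theta=\mathrm{Ad}_h^{-1}\sigma$ is an orthogonal involution. Its $(-1)$-eigenspace is both $h^{-1}T_hX$ and the space of gradients $Df(h)$. The vector at $h$ generated by $-\ell(\xi)$ is the left translate of
$$(1-\theta)(R-\tfrac12)\xi+\tfrac12(1+\theta)\xi.$$
So every normal direction occurs. The vector is tangent to $X$ exactly when $\xi=Df(h)$ for some $f$, and it then equals $\{f,\cdot\}$. ∎

For $x\in X$ and $n\in\mathbb N$ we have
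$$n\cdot x=x'm,\qquad x'=\tau(n)\,x\,\gamma(n)^{-1}\in X,\qquad m=\gamma(n)n^{-1}.\tag{3}$$
Since $\gamma$ is nilpotent, $(x,n)\mapsto(x',m)$ is an automorphism of $X\times\mathbb N$. An element $g\in Bw_0B$ is determined by $gN$ and $Ng$. Hence the action gives an isomorphism
$$\mathbb N\times(X\cap\mathbb Bw_0\mathbb B)\ \cong\ \{(h_1,h_2): Nh_1N=Nh_2^{-1}N\subset Bw_0B\}.\tag{4}$$

For a $\tau$-orbit $O$ put $\omega_O=\sum_{i\in O}\omega_i$. These weights form a basis of
$$\Lambda^\tau=\{\lambda:\langle\lambda,\tau\alpha^\vee\rangle=\langle\lambda,\alpha^\vee\rangle\text{ for }\alpha\in I\}.$$
Let $\mathsf V$ be the irreducible module of highest weight $\omega_O$. Let $\mathsf V^S$ be the $\mathbb L_S$-submodule generated by the highest vector. Define $\phi:\mathsf V\to\mathsf V^J\to\mathsf V^I\subset\mathsf V$ as the projection, followed by the isomorphism that intertwines $\tau^{-1}$ and fixes the highest vector. Set
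$$\psi_O(h)=\operatorname{tr}(\phi h).$$
This function is $\mathbf L$-semi-invariant, with character $\omega_O(t'/t)$ on $\mathbf T$. The restrictions of the $\psi_O$ to $X$ will be the frozen variables.

Grade $\mathsf V$ by the classes of $\omega_O-\mu$ modulo $\mathbb ZK$, where $\mu$ runs over the weights. The map $\phi$ preserves the total height of this degree, and fixes no nonzero degree. So on $\mathbb P_K^-$ the trace can be computed on $\mathsf V^K$. In particular, $\psi_O=e^{\omega_O}$ on $\mathbb P_K^-$ when $O$ is a string.

Let $W$ be the group of $\tau$-fixed elements in the Weyl group of $K$. It is generated by the longest elements $w_O$ of the cycles. These act on $\Lambda^\tau$ as reflections:
$$w_O\mu=\mu-\langle\mu,\alpha^\vee\rangle\alpha_O\qquad(\alpha\in O).$$
Here $\alpha_O$ is the sum of the roots in $O$, doubled if $O$ contains adjacent nodes.

The restriction $\psi_O|_{\mathbb H}$ is a $W$-invariant element of $\mathbb C[\Lambda^\tau]$ with highest term $e^{\omega_O}$. The usual triangularity argument gives
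$$\mathbb C[\Lambda^\tau]^W=\mathbb C[\psi_O^{\pm1}\ (O\text{ a string}),\ \psi_O\ (O\text{ a cycle})].$$

Put $\tilde{\mathcal S}=\operatorname{Spec}\mathbb C[\Lambda^\tau]$ and $\mathcal S=\tilde{\mathcal S}/W$. Let $V=(\mathbb QK)^\tau$ be the reflection representation of $W$. The torus $\mathcal E=\mathbb H/\mathbf T$ has character lattice $M_0=\Lambda\cap V$. Over $\mathbb Q$, the lattice $\Lambda^\tau$ is the direct sum of $V$ and the span of the string weights.

**Lemma 5.** Let $\mathbf P=\mathbf L\cap(\mathbb P_K^-)^2$. The action identifies $\mathbf L\times_{\mathbf P}\mathbb P_K^-$ with
$$\mathbb G^\circ=\{\psi_O\neq0\text{ for all strings }O\}.$$

*Proof.* Suppose $p'q_1p^{-1}=q_2$, with $(p',p)\in\mathbf L$ and $q_1,q_2\in\mathbb P_K^-$. If $p\in\mathbb P_S^-$ with $S\supset K$, then $p'\in\mathbb P^-_{\tau(S\cap I)}$, and hence $p\in\mathbb P^-_{\tau(S\cap I)}$. Iterating from $S=\Pi$ gives $(p',p)\in\mathbf P$. So the map is injective. The dimensions agree, so it is an open immersion.

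The unipotent radical $\{(u,\tau^*u):u\in\mathbb U_K^-\}$ of $\mathbf P$ acts simply transitively on $\mathbb U_K^-l$ for each $l\in\mathbb L_K$. This is because $\mathrm{Ad}_l\tau^*$ is nilpotent on $\mathbb U_K^-$. So the image is $\mathbf L\times_{\mathbf M}\mathbb L_K$ with $\mathbf M$ reductive. It is therefore affine, and its complement is a divisor.

An equation $f$ of a component of this divisor is semi-invariant and has no zeros on $\mathbb P_K^-$. It restricts there to a multiple of a character $e^\lambda$. Invariance under the pairs $(\tau g,g)$ gives $\lambda\in\Lambda^\tau$. So $f$ agrees on $\mathbb P_K^-$ with a multiple of a Laurent monomial in the string functions. By semi-invariance they agree everywhere. ∎

**Lemma 6.** Let $\mathrm{vol}$ be the Haar form on $X\cong G$. The form $\mathrm{vol}/\prod_O\psi_O$ is invariant under $\mathbb T$ and under all Hamiltonian fields.

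*Proof.* The product has character $\rho(t'/t)$, where $\rho=\sum\omega_i$. This character is trivial on $\mathbb T$. By the proof of Lemma 4, $\{f,\log\prod\psi_O\}=\langle\rho,Df\rangle$.

The divergence of $\{f,\cdot\}$ with respect to $\mathrm{vol}$ is computed by applying the Lie bracket to the skew part of the $r$-matrix. Its standard terms give $\frac12\sum_{\alpha>0}\langle\alpha,Df\rangle=\langle\rho,Df\rangle$. The terms $[\gamma^ke_\alpha,e_{-\alpha}]$ with $k\ge1$ vanish, because their weights are nonzero and have height zero. So the two quantities agree. ∎

## 4. The spectral cover

Let $\mathbf B=\mathbf L\cap(\mathbb B^-)^2$, and put
$$\hat{\mathbb G}=\mathbf L\times_{\mathbf B}\mathbb B^-,\qquad \hat X=X\times_{\mathbb G}\hat{\mathbb G},\qquad X^\circ=X\cap\mathbb G^\circ.$$
By Lemma 5 the map $q:\hat X\to X^\circ$ is projective.

For $\mu\in\Lambda^\tau$, the character $e^\mu$ of $\mathbb B^-$ extends to a semi-invariant unit on $\hat{\mathbb G}$. This gives maps $\hat X\to\tilde{\mathcal S}$ and $\epsilon:\hat X\to\mathcal E$. The second projection of $\mathbf L$ gives a map $\hat X\to\mathbf L/\mathbf B\subset\mathbb G/\mathbb B^-$.

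**Proposition 7.**

(a) The map $\epsilon$ is smooth, and $q$ contracts no divisor. Over a dense open subset of $\mathcal E$:

* $\hat X=X^\circ\times_{\mathcal S}\tilde{\mathcal S}$, and $q$ is an étale $W$-cover;
* the Hamiltonian vectors and $\mathfrak t$ span the tangent spaces to the fibres of $\epsilon$.

(b) The variety $\hat X$ is irreducible. It contains an open torus $\hat T$ on which $\epsilon$ is a split projection. Each prime divisor $C_k$ outside $\hat T$ dominates $\mathcal E$, with geometrically irreducible generic fibre. For any prime divisor $E\subset\mathcal E$, the $C_k$ restrict to linearly independent divisors on the fibre over the generic point of $E$.

(c) The group $\operatorname{Pic}\hat X$ is generated by line bundles pulled back from $\mathbb G/\mathbb B^-$. As a $W$-module, $\operatorname{Pic}(\hat X)_{\mathbb Q}\cong V$. The units on $\hat X$ are the nonzero multiples of the $e^\mu$, $\mu\in\Lambda^\tau$.

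Call a prime divisor *vertical* if it does not dominate $\mathcal E$. By (a) and (b), the vertical primes are the principal divisors $F_E=\epsilon^{-1}(E)$. So $\operatorname{Pic}\hat X$ is also the Picard group of the generic fibre of $\epsilon$. This defines the $W$-action in (c).

*Proof of (a).* Let $b\in\mathbb B^-$ have Levi part $l\in\mathbb L_K$. The fibre of $\hat{\mathbb G}$ over $b$ is the variety of Borel subgroups of $\mathbb G_K$ fixed by $\tau^{-1}\mathrm{Ad}_l$.

For $t\in\mathbb H$ over a dense open subset of $\mathcal E$, the operator $1-\mathrm{Ad}_t\tau^*$ is invertible on $\mathfrak n^-$. The unipotent radical of $\mathbf B$ then acts simply transitively on $\mathbb N^-t$. Each $\tau$-stable Bruhat cell contains exactly one fixed Borel subgroup. So over a dense open subset of $\mathcal E$,
$$\hat{\mathbb G}=\mathbf L\times_{\mathbf T}\mathbb H=\mathbb G^\circ\times_{\mathcal S}\tilde{\mathcal S},\tag{5}$$
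and the fibres over $\mathcal E$ are $\mathbf L$-orbits.

For arbitrary $t$, the automorphism $\tau^{-1}\mathrm{Ad}_t$ is semisimple. Its fixed Borel subgroups form finitely many flag varieties of its connected fixed group [St]. Multiplying $t$ by a regular unipotent element of that group gives an element of $t\mathbb N^-$ with finite fibre. So $\hat{\mathbb G}\to\mathbb G^\circ$ is quasi-finite outside an $\mathbf L$-stable set of codimension at least two.

By Lemma 4, $\mathbf L\times\hat X\to\hat{\mathbb G}$ is smooth. Hence these statements, and smoothness over $\mathcal E$, pass to $\hat X$. The claim about tangent spaces is the second part of Lemma 4.

*Proof of (b).* Since $G$ has no factor $SL_2$, no simple root is dominant. Hence
$$s_j\omega_k\ne-\omega_i\quad\text{for all }i,j,k.\tag{6}$$
In particular, $w_0s_j$ and $s_jw_0$ involve every simple reflection.

Stratify $\hat X$ by the preimages $\hat X_w$ of the cells $\mathbb Nw\mathbb B^-/\mathbb B^-$, for $w$ in the Weyl group of $I$. The scheme
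$$\mathcal V_w=\{(x,n)\in X\times\mathbb N:\ n\cdot x\in\tau(\bar w)\mathbb B^-\bar w^{-1}\}$$
is an affine bundle of rank $\ell(w)$ over $\hat X_w$. Write $\bar w=(a,b)$ and $\tau(\bar w)=(a',b')$. By (3),
$$\mathcal V_w\cong\{(g,m_1,m_2)\in G\times N^2:\ h_1=gm_1\in a'B^-a^{-1},\ \ h_2=g^{-1}m_2\in b'B^-b^{-1}\}.$$
So $\hat X_w$ has the same dimension as the set
$$\{g:\ g\in a'B^-a^{-1}B,\ \ g^{-1}\in b'B^-b^{-1}B\}.$$
The two conditions have codimensions $\ell(a)$ and $\ell(b)$.

Suppose $\ell(a)=\ell(b)=1$. The closures of the two conditions are then the prime divisors $\Delta_{a'\omega_i,\omega_i}(g)=0$ and $\Delta_{b'\omega_k,\omega_k}(g^{-1})=0$. If they coincided, comparing weights would give $b'\omega_k=-\omega_i$ and $a'\omega_i=-\omega_k$. One of $a',b'$ has length at most one, so this contradicts (6).

Thus strata with $\ell(w)\ge2$ have codimension at least two, and strata with $\ell(w)=1$ have positive codimension.

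*The open stratum.* For $w=1$ we get
$$\hat X_1\cong\{g:\ g,g^{-1}\in B^-B\}=\bar w_0^{-1}G^{w_0,w_0}.$$
Since $\hat X$ is smooth of pure dimension $\dim G$, it is irreducible. The Cartan part of $(h_1,h_2)$ is given, up to signs, by the frozen minors.

Choose a double reduced word in which every letter occurs at least three times. For example, take the two opposite bipartite words for $w_0$. Let $\hat T$ be its torus. By (F1), the divisors of $\hat X_1\setminus\hat T$ are the zero sets of the exchange binomials in the neighbouring tori. Each binomial has degree one in another mutable variable. So each of these zero sets is the product of $\mathcal E$ with a torus, and meets no other boundary divisor.

*The strata of length one.* Say $w=(s_i,1)$. Then $\mathcal V_w$ is open in the space of pairs $(h_1,m_1)$, so it is reduced and irreducible. By (4) it contains the open set of pairs
$$(h_1,h_2)\in\tau(\bar w)\mathbb B^-\bar w^{-1}\quad\text{with}\quad Nh_1N=Nh_2^{-1}N\subset Bw_0B.$$
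One of the two factors lies in $\bar s_jB^-\bar v'^{-1}$ and the other in $B^-\bar v^{-1}$, where $\ell(v),\ell(v')\le1$.

The first factor ranges over an $H$-stable open set, which is nonempty because $v'\le s_jw_0$. For the second factor $h$, the map $h\mapsto\bar w_0hN$ is an affine bundle over $BuB/N$, with $u=w_0v$. In the chart (F1), the minors $\Delta_{\omega_k,\omega_k}$ record $NhN$, and the minors $\Delta_{u\omega_k,\omega_k}$ record the Cartan part of $h\bar v$. By (6) these are distinct coordinates.

So an open subset of $\mathcal V_w$ maps onto $\mathbb H$, by its Cartan part, with irreducible fibres. Therefore $\hat X_w\to\mathcal E$ is surjective, with geometrically irreducible generic fibre.

To prove independence, restrict a relation first to $\hat X_1$, and then to the disjoint strata of length one.

*Proof of (c).* The stratum $\hat X_1$ is factorial, and its units are the multiples of the $e^\mu$, $\mu\in\Lambda$. Therefore
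$$\operatorname{Pic}\hat X=\operatorname{coker}(\operatorname{div}:\Lambda\to\mathbb Z^I).$$
It is generated by pullbacks of Schubert divisors. The kernel of $\operatorname{div}$ contains $\Lambda^\tau$. So the rank of $\operatorname{Pic}\hat X$ is at least $|I|-\operatorname{rk}(\Lambda/\Lambda^\tau)$, which is the number of cycles, that is, $\dim V$.

By (5), characters of $\mathbf T$ map $W$-equivariantly onto $\operatorname{Pic}\hat X$. The characters $\mu(t'/t)$ map to zero, because $e^\mu$ trivializes the corresponding bundles. Thus $\operatorname{Pic}(\hat X)_{\mathbb Q}$ is a quotient of
$$\Lambda_{\mathbb Q}/\langle\alpha-\tau\alpha:\alpha\in I\rangle\cong V\oplus(\text{trivial}).$$
It has no $W$-invariants, because $X$ is factorial. So it equals $V$.

The rank bound is therefore an equality. Since $\Lambda^\tau$ is saturated, $\ker(\operatorname{div})=\Lambda^\tau$. ∎

## 5. Every log-canonical torus yields a seed

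Assume that $T\subset X$ is an open torus with log-canonical coordinates. The ring $A=\mathbb C[X]$ is factorial with only constant units. So the prime equations of the components of $X\setminus T$ form a basis of the monomials on $T$.

Call a divisor *Poisson* if all Hamiltonian fields are tangent to it. If $\{\log f,\cdot\}$ is a regular vector field, then all zeros and poles of $f$ are Poisson. This applies to Casimirs. By Lemma 4 it applies to the $\psi_O$. The divisors $q(F_E)$ are also Poisson, being components of divisors of Casimirs.

Let $x_1,\dots,x_r$ be the equations of the non-Poisson components $D_1,\dots,D_r$ of $X\setminus T$. Let $f_1,f_2,\dots$ be the equations of the remaining components.

### Step 1. The $x_j$ are $\mathbb T$-homogeneous

Write $\{z^a,z^b\}=\Omega(a,b)z^{a+b}$ for the monomials on $T$. Expand $\xi\in\mathfrak t$ as $\sum_cz^c\partial_{v_c}$, where $\partial_vz^a=v(a)z^a$. Each summand is a Poisson derivation, which means that
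$$v_c(a)\Omega(c,b)=v_c(b)\Omega(c,a).$$
So $v_c$ is proportional to $\Omega(c,\cdot)$ whenever $c\notin\ker\Omega$.

Suppose such a $c$ occurs. Order the lattice modulo $\ker\Omega$ so that the largest class that occurs is positive. The top part of $\xi$ is then $\kappa z^c\partial_{\Omega(c,\cdot)}$, with $\kappa\ne0$ a Casimir.

Take a coordinate $z^a\in A$ with $\Omega(c,a)\neq0$. The top part of $\xi^kz^a$ is $(\kappa\,\Omega(c,a)z^c)^kz^a$. These elements are linearly independent, which contradicts local finiteness of the torus action on $A$.

Hence $\xi(z)/z$ is a Casimir for every coordinate $z$. A Casimir has no pole on $D_j$. So $D_j$ is $\mathbb T$-stable, and $x_j$ is homogeneous.

### Step 2. The $f_i$ and the $\psi_O$ generate the same field

For each coordinate $z$, the Laurent polynomial $\{\log z,\psi_O\}$ is divisible by $\psi_O$. Its Newton polytope lies in that of $\psi_O$, so it is a constant multiple of $\psi_O$. Thus $\psi_O$ is a monomial times a Casimir.

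Every monomial $z^a$ occurring in $\psi_O$ then satisfies $\{\log z^a,\cdot\}=\{\log\psi_O,\cdot\}$. This field is regular, so $z^a$ involves only the $f_i$.

Conversely, $\{\log f_i,\cdot\}$ is regular, and it is $\mathbb T$-invariant by Step 1. So each weight component of $f_i$ has a $\mathbb T$-stable Poisson divisor. By Proposition 7(a) this divisor is vertical on $\hat X$. By Proposition 7(c), the component lies in $\mathbb C[\Lambda^\tau]^W$.

The $\psi_O$ are algebraically independent, since $\hat X_1\to\tilde{\mathcal S}$ is surjective. So $(x,\psi)$ is a homogeneous log-canonical system of birational coordinates.

On $\hat X$ it gives a lattice of log-canonical monomials $M=\Lambda^\tau\oplus\mathbb Z^r$, whose skew form we again call $\Omega$. By Proposition 7(a),
$$\{a\in M_{\mathbb C}:\ \Omega(a,\cdot)=0\text{ and }a\text{ has }\mathbb T\text{-weight }0\}=(M_0)_{\mathbb C}.\tag{7}$$

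### Step 3. The chart

Let $k$ be the number of $\tau$-orbits. We claim that
$$\Phi=(x,\psi):\{x_1\cdots x_r\ne0\}\to(\mathbb C^*)^r\times\mathbb C^k$$
is an isomorphism, and that up to a constant
$$\mathrm{vol}=\bigwedge d\log x_j\wedge\bigwedge d\psi_O.\tag{8}$$

By Lemma 6, the ratio of the two forms in (8) is a $\mathbb T$-invariant Casimir. So it is a $W$-invariant rational function on $\mathcal E$.

Consider a divisor $F=q(F_E)$. It is Poisson, so it meets the domain of $\Phi$. The Hamiltonian fields and $\mathfrak t$ are tangent to $F$ and annihilate $\mathbb C[\mathcal E]^W$. By (7), they move the $x_j$ and the string functions independently. The algebra $\mathbb C[\mathcal E]^W$ has transcendence degree $\dim\mathcal E-1$ on $F$. So $\Phi(F)$ has dimension $\dim X-1$, and $\Phi$ is an isomorphism at the generic point of $F$.

The ratio is therefore a $W$-invariant unit on $\mathcal E$, hence a constant. So $\Phi$ is étale and birational, hence an open immersion. Its image is affine. An equation of a missing divisor would be a unit on the source, hence a monomial in the $x_j$. So $\Phi$ is onto.

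### Step 4. Exchange relations

Put
$$X_j=\{x_i\ne0\text{ for all }i\ne j\},\qquad Y_j=\operatorname{Spec}\mathbb C[\psi,\ x_i^{\pm1}\ (i\ne j)].$$
By (8), the form $dx_j\wedge\mathrm{vol}_{Y_j}$ vanishes to order exactly one along $D_j$.

Let $e$ be the codimension of the image of $D_j$ in $Y_j$. The order of vanishing is at least $e$, and it is zero if $e=0$. So the image is dense in an irreducible hypersurface $P_j=0$. The order is also at least $\operatorname{ord}_{D_j}P_j$. So $x_j'=P_j/x_j$ is regular on $X_j$ and does not vanish identically on $D_j$.

The birational map
$$X_j\to\{x_jx_j'=P_j\}\subset\mathbb C^2\times Y_j\tag{9}$$
is an isomorphism where $x_j\ne0$. By (8) it is étale where $x_j'\ne0$. It is thus an isomorphism in codimension one between normal affine varieties, hence an isomorphism.

The field $\{\log z,\cdot\}$ is tangent to $D_j$ for every variable $z\ne x_j$, and so is $\mathfrak t$. Hence $P_j$ is homogeneous for all these fields. In particular, replacing $x_j$ by $x_j'$ preserves log-canonicity.

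The polynomial $P_j$ is not homogeneous for $\{\log x_j,\cdot\}$. Otherwise $\{x_j,x_j'\}\in\mathbb Cx_jx_j'$, and $D_j$ would be Poisson.

Consider the monomials in $M$ of weight zero that omit $x_j$ and commute with all variables other than $x_j$. By (7) and the last paragraph, they form a lattice $M_0\oplus\mathbb Zy_j$. Here
$$\Omega(y_j,a)=\delta_j\cdot(\text{exponent of }x_j\text{ in }a),\qquad\delta_j\ne0.$$
The $y_j$ are primitive and linearly independent in $M/M_0$.

Let $\beta_{ij}$ be the exponent of $x_i$ in $y_j$. Skew-symmetry of $\Omega$ gives
$$\beta_{ij}/\delta_j=-\beta_{ji}/\delta_i.\tag{10}$$
Up to a monomial, $P_j$ is a polynomial in $y_j$ over $\mathbb C[\mathcal E]$ with nonzero constant term. Let $Z_j$ be its set of roots. They are simple, by Proposition 7(a).

### Step 5. The roots are multiples of characters

On the geometric generic fibre of $\epsilon$, the components $D_{j,\zeta}$ of $\{x_j=0\}$ correspond to the roots $\zeta\in Z_j$. The complement of all these divisors is a torus. So the Picard group of this fibre is
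$$\bigoplus_j\ \mathbb Z[Z_j]\Big/\mathbb Z\sum_{\zeta\in Z_j}\zeta.\tag{11}$$

By Proposition 7(b), the absolute Galois group of $\mathbb C(\mathcal E)$ acts trivially on this group. So all the roots lie in $\mathbb C(\mathcal E)$. The $D_{j,\zeta}$ are then divisors on $\hat X$, and (11) is $\operatorname{Pic}\hat X$. Since $D_j$ is irreducible, $W$ is transitive on $Z_j$.

**Lemma 8.** Every $\zeta\in Z_j$ is a unit on $\mathcal E$.

*Proof.* Fix a prime divisor $E\subset\mathcal E$, and let $F$ be the fibre of $\epsilon$ over its generic point. We first show that the divisors $D_{j,\zeta}|_F$ are linearly independent.

Suppose an integer combination $\mathcal D$ restricts to zero. Write $\mathcal D=\operatorname{div}f+\sum n_kC_k$. Then $f|_F$ is a unit on the torus $\hat T\cap F$. After multiplying $f$ by a character of $\hat T$, we may assume that $f|_F\in\mathbb C(E)$. Proposition 7(b) now gives $n_k=0$ for all $k$.

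So $\mathcal D=\operatorname{div}f$. By Step 3, $f$ is a multiple of a monomial in $M$. It is constant on $F$, so this monomial lies in $M_0$. Hence $\mathcal D=0$.

Now put $\hat D_j=\operatorname{div}x_j=\sum_\zeta D_{j,\zeta}$ on $\hat X$. By (10), we have an equality of codimension-two cycles:
$$\sum_j\delta_j^{-1}\operatorname{div}(y_j|_{\hat D_j})=\sum_{i\ne j}\delta_j^{-1}\beta_{ij}\,\hat D_i\cdot\hat D_j=0.$$
On $D_{j,\zeta}$ we have $y_j=\zeta$. Taking the components lying over the generic point of $E$ gives
$$\sum_{j,\zeta}\delta_j^{-1}\operatorname{ord}_E(\zeta)\,D_{j,\zeta}|_F=0.$$
So $\operatorname{ord}_E\zeta=0$. ∎

The hypersurface $P_j=0$ has no vertical component. Therefore
$$P_j=\kappa_0\,\mathsf m_0\prod_{\zeta\in Z_j}(1+\kappa_\zeta\mathsf m_\zeta),\tag{12}$$
with nonzero constants $\kappa$, and monomials $\mathsf m_0\in M$ and $\mathsf m_\zeta\equiv y_j\pmod{M_0}$. The group $W$ acts trivially on $M/M_0$. So it fixes $\mathsf m_0$ and permutes the factors.

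### Step 6. The map $\tau$ is admissible

By Proposition 7(c), the module (11) is rationally isomorphic to $V$. A reflection has the eigenvalue $-1$ exactly once, so it acts on $\bigsqcup Z_j$ as a single transposition. A transitive group generated by transpositions is the full symmetric group. Hence
$$W=\prod_j\operatorname{Sym}(Z_j)$$
as a reflection group.

On the other hand, the irreducible factors of $W$ correspond to the $\tau$-orbits of components of $K$. Each is the fixed subgroup of a Weyl group under the first-return diagram automorphism. Such a group has type A in only two cases: a component of type A with trivial return map, and a component $A_2$ whose two nodes are exchanged. We must exclude the second case.

In that case the components form one cycle $O$. Put $\vartheta=\sum_{\alpha\in O}\alpha$, so that $\alpha_O=2\vartheta$. For the corresponding $j$, equations (9) and (12) present $\tilde X_j=(X_j\cap X^\circ)\times_{\mathcal S}\tilde{\mathcal S}$ as
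$$xx'=ab,\qquad a=1+\kappa\mathsf m,\qquad b=1+\kappa\mathsf m\,e^{-2d\vartheta},\qquad d\ne0.$$
Along $x=x'=a=b=0$, this is locally a threefold node times a smooth variety. Its class group is generated by $D=\{x=a=0\}$.

By Proposition 7(a), $\hat X$ restricts to a small projective resolution of $\tilde X_j$. Such a resolution is determined by a relatively ample divisor class. So it is one of the two standard resolutions of the node. Over every singular point it contains a curve $\Gamma$ with $D\cdot\Gamma=\pm1$.

Choose the singular point over a general point of the locus $e^\vartheta=1$ in $\mathcal E$. Then $\Gamma$ consists of Borel subgroups fixed by $\tau^{-1}\mathrm{Ad}_l$, and hence by its semisimple part. That part is conjugate to $\tau^{-1}\mathrm{Ad}_t$, where $e^\vartheta(t)=1$.

On the other factors of $\mathbb G_K$, this automorphism fixes finitely many flags. On $\mathbb G_O$ it is conjugate to $\tau^{-1}$, whose return map is the orthogonal involution of $SL_3$. The flags fixed by that involution are the pairs $(L,L^\perp)$ with $L$ an isotropic line. They form a conic, on which both fundamental line bundles have degree two.

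So every line bundle from $\mathbb G/\mathbb B^-$ has even degree on $\Gamma$. By Proposition 7(c) this contradicts $D\cdot\Gamma=\pm1$. We have proved (ii)⇒(i).

### Step 7. The seed

If $|Z_j|=1$, then (12) is a binomial in the $x_i$ and the string functions.

Suppose $|Z_j|=n>1$. Let $O_1,\dots,O_{n-1}$ be the corresponding cycles, in their Dynkin order. One monomial $\mathsf m_\zeta$ is fixed by all generators of $W$ except $w_{O_1}$. So it equals $e^{d\omega_{O_1}}$ times an invariant monomial, with $d\ne0$.

Suppose $|d|>1$. Then two factors of (12) vanish together over the locus where $e^{\alpha_{O_1}}$ is a nontrivial $d$-th root of unity. The map $\tilde{\mathcal S}\to\mathcal S$ is étale at a general point of that locus. So (9) would be singular, which is impossible.

Hence $d=\pm1$. Inverting $y_j$ if necessary, take $d=1$. The $s$-th elementary symmetric function of the orbit of $e^{\omega_{O_1}}$ is a Laurent monomial in the string functions, times the orbit sum of $e^{\omega_{O_s}}$. That orbit sum is $\psi_{O_s}$, because $\mathsf V^K$ is minuscule.

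So $P_j$ has $n+1$ monomial terms. Its $s$-th interior term contains $\psi_{O_s}$ to the first power, and this variable occurs in no other term of any $P_i$.

Normalize each $P_j$ to be a polynomial not divisible by any variable. The ratios of the extreme terms of the $P_j$ are multiplicatively independent, because the $y_j$ are independent modulo $M_0$. This gives full rank. It also lets us rescale the $x_i$, the string functions and the $P_j$ so that all extreme coefficients equal $1$. Rescaling the cycle functions makes the other coefficients equal to $1$.

By (10), the $\delta_j$ have rational ratios on each connected component of the graph of $\beta$. Inverting some $y_j$ makes these ratios positive. Then $\beta$ is skew-symmetrizable, and we have a seed.

### Step 8. Mutation and completeness

Fix $l$. The element $x_l'=P_l/x_l$ lies in $A$. By (9), it defines a non-Poisson prime divisor in $X_l$.

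It does not vanish identically on $D_j$ for $j\ne l$. Indeed, $P_l|_{x_j=0}$ is either a monomial or $P_l$ itself, and neither is divisible by $P_j$. So $x_l'$ is prime in $A$. By (9), the mutated variables again define a log-canonical open torus, and Steps 1–4 apply to it.

On $D_j$ we have $x_l=(P_l|_{x_j=0})/x_l'$. If $\beta_{lj}\neq0$, this is an invertible monomial substitution. If $\beta_{lj}=0$, then $P_j$ does not involve $x_l$. In both cases, the irreducible relation on $D_j$ among the new variables is exactly the mutated exchange polynomial.

By induction, every seed is regular and log-canonical, and $A$ lies in its Laurent ring by Step 3. Conversely, suppose a function lies in the Laurent rings of one seed and of its neighbours. It then has no pole along any prime divisor of $X$, so it lies in $A$. This proves (ii)⇒(iii).

Finally, ratios of terms of the $P_j$ span $M_0+\sum\mathbb Zy_j$ over $\mathbb Q$. So the gradings that make all exchange relations homogeneous form a space whose dimension is the number of strings. This is $\dim\mathbb T$, and $\mathbb T$ acts with finite kernel. Hence $\mathbb T$ gives the global toric action.

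## 6. Constructing a log-canonical torus

Write $\equiv$ for equality modulo $\mathbb Cff'$. For functions $f,f'$ on $\mathbb G$, put $a=\nabla^Lf$ and $b=\nabla^Rf$, and define $a',b'$ likewise.

**Lemma 9.** Let $f,f'$ be $\mathbb N$-invariant and $\mathbf T$-homogeneous on an invariant open subset of $\mathbb G$. There is a constant vector $\eta\in\mathbb CJ$ with
$$f\langle\eta,\tau\alpha\rangle=\langle b,\tau\alpha\rangle-\langle a,\alpha\rangle\qquad(\alpha\in I).$$
The function
$$\Theta(f,f')=\langle b_>,b'_<\rangle-\langle a_>,a'_<\rangle+f\langle\eta,b'\rangle$$
is $\mathbb N$-invariant, and $\{f|_X,f'|_X\}\equiv\Theta(f,f')|_X$.

*Proof.* The vector $\eta$ exists because $(\tau\alpha,\alpha)\in\mathrm{Lie}\,\mathbf T$.

Invariance gives $a_<=\gamma^*\sigma b_<$. So $d=D(f|_X)=a-\sigma b$ satisfies $d_<=-(1-\gamma^*)\sigma b_<$. By (1),
$$\langle Rd,d'\rangle=-\langle d_>,\sigma b'_<\rangle+\langle a_<,d'_>\rangle+\langle Rd_0,d'_0\rangle.$$
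On $X$ we have $\frac12\langle d,d'\rangle=\langle a,d'\rangle$. Subtracting gives
$$\{f,f'\}=\langle b_>,b'_<\rangle-\langle a_>,a'_<\rangle+\langle Rd_0-a_0,d'\rangle.$$

For $\xi\in\mathfrak h$, the pairing $\langle Rd_0-a_0,\xi\rangle$ is the derivative of $f$ along $\ell(\xi)\in\mathrm{Lie}\,\mathbf T$. So $Rd_0-a_0=f\nu$ with $\nu$ constant. Taking $\xi=\alpha-\gamma\alpha$ shows that $(\sigma\nu+\eta,\nu)\in\mathrm{Lie}\,\mathbf T$. Hence $f\langle\nu,d'\rangle\equiv f\langle\eta,b'\rangle$.

For invariance, rewrite $\Theta$ as
$$\Theta=\langle\mathrm{pr}_{\mathfrak u_J}b+\mathrm{pr}_{\mathfrak g_J}b-\tau\,\mathrm{pr}_{\mathfrak g_I}a,\ b'\rangle.$$
For $n\in\mathbb N$ we have $\tau n\in\mathbb G_J$, and invariance of $f$ gives $a\in\mathfrak p_I$. So under $n$, both entries of this pairing transform by $\mathrm{Ad}_{\tau n}$. ∎

Now assume that $\tau$ is admissible. By Lemma 5, $\mathbb N\times_{\mathbb N_K}\mathbb P_K^-$ is open in $\mathbb G$. So homogeneous $\mathbb N_K$-invariant functions on $\mathbb P_K^-$ extend to functions as in Lemma 9.

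It suffices to compute $\Theta$ on $\mathbb P_K^-$. There we may use any extensions, keeping $\eta$ fixed. Indeed, a function vanishing on $\mathbb P_K^-$ has both gradients in $\mathfrak u_K^-$, and contributes zero.

### The coordinates

Choose a reduced word for the longest element of the Weyl group of $\mathbb G$ that begins with the longest element $w_K$ of $K$. The first family of coordinates consists of the distinct minors
$$z=\Delta_{u\omega_i,\omega_i},\qquad u\text{ a prefix of length at least }\ell(w_K).$$
They are invariant under $\mathbb N_K$ on the left and $\mathbb N$ on the right.

Multiplication identifies $\mathbb N_K\times\bar w_K\mathbb Bw_Kw_0\mathbb B$ with $\mathbb Bw_0\mathbb B$. So by (F1), the $z$ are coordinates on a torus $T_z$ of $(\mathbb N_K,\mathbb N)$-double cosets.

Each of these double cosets has a unique representative in $\bar w_K\mathbb H\mathbb U_K^-$. So the nonvanishing locus of the $z$ in $\mathbb P_K^-$ is $\mathbb N_K\times T_z\times\mathbb N_K$. Its quotient by the twisted action of $\mathbb N_K$ is
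$$T_z\times_{\mathbb H}\big(\mathbb N_K\bar w_K\mathbb H\mathbb N_K/\mathbb N_K\big).\tag{13}$$
The map $T_z\to\mathbb H$ is given by the coordinates $\Delta_{w_K\omega_i,\omega_i}$.

Next take a $\tau$-orbit of $m$ components of type $A_{n-1}$. By admissibility, we can choose their standard representations $\mathbb L_K\to GL_n$ compatibly with $\tau$. An element of $\mathbb L_K$ then gives matrices $g_1,\dots,g_m$. The group $\mathbb N_K$ acts on them by $g_v\mapsto n_{v-1}g_vn_v^{-1}$, where $n_0=n_m$.

Put $A_v=g_1\cdots g_v$ and $U=A_m$. Take the functions of $U$ listed in (F3). If $m\ge2$, also take the determinants in (F2). All these functions are $\mathbb N_K$-invariant and $\mathbf T$-homogeneous.

The functions in (F3) are $n(n+1)/2$ independent invariants of $N$-conjugation. Any other regular invariant is algebraic over them, so its Laurent expansion in that cluster involves no other variables. They are therefore coordinates on an open torus in $Bw_0B/\mathrm{Ad}\,N$.

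For $m\ge2$, the space of tuples $(g_v)$ modulo $N^m$ with these functions nonzero is the fibre product of this torus with the torus of (F2). The product is taken over the double coset $NUN$, whose coordinates $\varphi_{k,n-k}$ and $\det U$ belong to both lists. So it is a torus. Its coordinates include, up to a monomial change, those of the double cosets $Ng_vN$, which are functions of the $\mathbb H$-part in (13).

Doing this for every orbit of components gives an open torus in (13).

Finally, the condition in (4) identifies, up to sign, each coordinate $\Delta_{w_0\omega_i,\omega_i}$ of the first factor of $\mathbb G$ with one of the second factor. It therefore cuts out a torus. By (4), this torus is an open subset of $X$.

### Log-canonicity

By skew-symmetry, it suffices to check each pair of coordinates in one order.

*Pairs involving a minor.* Let $f'=\Delta_{u'\omega',\omega'}$. It is homogeneous on the left and $a'_<=0$. So $\Theta\equiv\langle b_>,b'\rangle$.

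If $f$ is a function of the Levi part, then $b_>\in\mathfrak n_K$, and this pairing vanishes. If $f=\Delta_{u\omega,\omega}$ with $u$ a prefix of $u'$, then
$$b_>\in\mathfrak n\cap\mathrm{Ad}_u\mathfrak n^-\subset\mathrm{Ad}_{u'}\mathfrak n^-,$$
and it vanishes again. This is the argument of [KZ].

*Pairs of Levi functions.* These are homogeneous for the centre of $\mathbb L_K$, so
$$\Theta\equiv\langle\mathrm{pr}_{\mathfrak g_K}b-\tau\,\mathrm{pr}_{\mathfrak g_K}a,\ b'\rangle.$$
This vanishes for functions attached to different orbits of components.

For a single orbit, let $a_v,b_v$ be the gradients of $f$ in $g_v$. Regard $f$ as a $GL_n$-invariant function of $A_0,\dots,A_m$, and let $\mu_v$ be its gradient for left multiplication of $A_v$. Then
$$\mathrm{Ad}_{A_v}b_{v+1}=\sum_{w>v}\mu_w,\qquad \mathrm{Ad}_{A_v}a_v=\sum_{w\ge v}\mu_w,\qquad b_1=-\mu_0.$$
Up to a constant factor,
$$\Theta\equiv\operatorname{tr}\big((b_1-a_m)b_1'\big)-\sum_{0<v<w\le m}\operatorname{tr}(\mu_v\mu_w').\tag{14}$$
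By invariance and homogeneity, $b_1-a_m$ is upper triangular, with diagonal equal to $f$ times a constant matrix.

If $f$ and $f'$ are functions of $U$, only the first term of (14) survives. It is $\equiv$ their $\pi^\dagger$-bracket, so (F3) applies.

If $f'$ is a determinant from (F2), then $b_1'$ is upper triangular, with diagonal equal to $f'$ times a constant matrix. So the first term is $\equiv0$. The sum vanishes if $f$ is a function of $U$, or a determinant with a larger index $s$.

It remains to treat two determinants with the same $s$, of types $(i,j,k)$ and $(i',j',k')$. We may assume $k'\le k$. The sum reduces to $\operatorname{tr}(\mu_{s-1}\mu_s')$. The image of $\mu_s'$ lies in the span of $A_s^{(k')}$, and $\mu_{s-1}$ kills $A_s^{(k)}$. So the trace is zero.

This proves (i)⇒(ii). Neither the torus nor the $\psi_O$ depend on $R|_{\mathfrak h}$. By Step 2, the $x_j$ are the boundary equations not lying in $\mathbb C(\psi)$. So the cluster structure does not depend on $R|_{\mathfrak h}$ either. Theorem 3 is proved. ∎

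## 7. Consequences

*Proof of Corollary 2.* In (a) we have $K=\varnothing$, so all exchange relations are binomial.

For (b), if $w_0=-1$ and $\gamma_r=\gamma_c$, then $\upsilon$ is the identity on its domain. For an oriented pair in type A, $\upsilon$ is increasing on each component, so every return map is trivial.

In (c), for $\mathrm{Spin}_{10}$ the map $\upsilon$ fixes $3$ and exchanges $4$ and $5$. It thus reverses a diagram $A_3$. For $SL_5$ it exchanges $3$ and $4$, reversing a diagram $A_2$.

For (d), Proposition 7(a) shows that the generic $\mathbb T$-leaves have codimension $\dim\mathcal E$, the number of cycles. Solving (3) on the open stratum, and undoing the translation by $\bar w_0$, shows that $q|_{\hat X_1}$ is the map
$$Y\mapsto\cdots\gamma_r^{*2}(y)\,\gamma_r^*(y)\;Y\;\gamma_c(x)\,\gamma_c^2(x)\cdots,\qquad y=[Y\bar w_0]_-,\quad x=[\bar w_0^{-1}Y]_+ ,$$
where the brackets denote Gauss factors. This is the map $\mathcal U$ of [LV]. So $\deg\mathcal U=|W|$, which equals one exactly in the aperiodic case. ∎

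**Remark 10.** Consider an exchange polynomial of degree $n>1$, and a simple root $\beta\notin K$. By Step 7, the exponent of the string variable of $\beta$ in the $s$-th term is a convex function of $s$. Its second differences are $-\langle\alpha_{O_s},\beta^\vee\rangle$. If these sum to at most one, the exponent is monotone in $s$.

When this holds for all $\beta$, the extreme coefficients are coprime in every seed, as in [GSV18]. This covers, for example, all the Poisson–Lie structures in types $C_n$, $D_{2n}$, $E_7$ and $E_8$. We do not claim this extra property in general.

## References

[BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III*, Duke Math. J. 126 (2005).

[CKPR] J.-L. Colliot-Thélène, B. Kunyavskiĭ, V. Popov, Z. Reichstein, *Is the function field of a reductive Lie algebra purely transcendental over the field of invariants for the adjoint action?*, Compos. Math. 147 (2011).

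[CS] L. Chekhov, M. Shapiro, *Teichmüller spaces of Riemann surfaces with orbifold points of arbitrary order and cluster variables*, arXiv:1111.3963.

[ES] I. Eisner, S. Stella, *Exotic cluster structures on $Sp_{2n}$*, arXiv:2611.22053.

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[GHK] M. Gross, P. Hacking, S. Keel, *Birational geometry of cluster algebras*, arXiv:1309.2573.

[GSV12] M. Gekhtman, M. Shapiro, A. Vainshtein, *Cluster structures on simple complex Lie groups and the Belavin–Drinfeld classification*, arXiv:1101.0015.

[GSV18] Same authors, *Drinfeld double of $GL_n$ and generalized cluster structures*, arXiv:1605.05705.

[GSV19] Same authors, *Plethora of cluster structures on $GL_n$*, arXiv:1902.02902.

[GSV20] Same authors, *Periodic staircase matrices and generalized cluster structures*, arXiv:1912.00453.

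[GSV23] Same authors, *A unified approach to exotic cluster structures on simple Lie groups*, arXiv:2308.16701.

[GSV26] Same authors, *A generalized cluster structure on $GL_n$ via birational Poisson maps*, arXiv:2603.12486.

[GV] M. Gekhtman, D. Voloshyn, *Generalized cluster structures related to Poisson duals of $SL_n$*, arXiv:2312.04859.

[KZ] M. Kogan, A. Zelevinsky, *On symplectic leaves and integrable systems in standard complex semisimple Poisson–Lie groups*, arXiv:math/0203069.

[LV] Z. Liu, D. Voloshyn, *Belavin–Drinfeld bivectors and Poisson deformations*, arXiv:2611.21263.

[LY] J.-H. Lu, M. Yakimov, *On a class of double cosets in reductive algebraic groups*, arXiv:math/0410006.

[QY] F. Qin, M. Yakimov, *Partially compactified quantum cluster structures on simple algebraic groups and the full Berenstein–Zelevinsky conjecture*, preprint (2025).

[St] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).

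[V] D. Voloshyn, *Multiple generalized cluster structures on $D(GL_n)$*, arXiv:2111.01771.

[Y] M. Yakimov, *Symplectic leaves of complex reductive Poisson–Lie groups*, arXiv:math/0004102.
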